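\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dft}{def}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\err}{err}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\renewcommand{\hat}{\widehat}
\numberwithin{equation}{section}

\title{Beyond the square-root rate in stochastic homogenization of the G equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

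\begin{document}
\begin{abstract}
We show that the G equation in a random incompressible flow with finite range of dependence homogenizes at the rate $\varepsilon^{1/2+\gamma}$, where $\gamma>0$ depends only on the dimension. The best earlier rate, due to Cooperman, was $\varepsilon^{1/2}\log^2(1/\varepsilon)$. The proof needs no curvature of the limit shape. It also gives a power saving in the variance bound for lattice first-passage percolation, in every dimension $d\ge2$ and every direction.
\end{abstract}
\maketitle

\section{Introduction}
Let $d\ge2$, let $V$ be a random divergence-free vector field on $\R^d$, and let $u_0\colon\R^d\to\R$ be Lipschitz. We study the viscosity solution of the G equation
\begin{equation}\label{g-eqn}
\begin{cases}
\partial_tu^\varepsilon-|\nabla u^\varepsilon|+V(\varepsilon^{-1}x)\cdot\nabla u^\varepsilon=0&\text{in }(0,\infty)\times\R^d,\\
u^\varepsilon(0,\cdot)=u_0&\text{in }\R^d,
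\end{cases}
\end{equation}
a model for a flame carried by a rapidly varying wind. The wind may be faster than the flame, so the Hamiltonian need not be coercive. Nevertheless, by a theorem of Cardaliaguet--Souganidis~\cite{CS}, $u^\varepsilon$ converges as $\varepsilon\to0$ to the solution $\overline u$ of a deterministic problem
\begin{equation}\label{eff-eqn}
\partial_t\overline u=\overline H(\nabla\overline u),\qquad\overline u(0,\cdot)=u_0.
\end{equation}

When $V$ has finite range of dependence, Cooperman~\cite{C1} bounded the error by $\varepsilon^{1/2}\log^3(1/\varepsilon)$, and later~\cite{C2} by $\varepsilon^{1/2}\log^2(1/\varepsilon)$. We show that, under the assumptions of~\cite{C1}, the exponent $\frac12$ is never sharp.

\begin{mainthm}\label{main}
There is $\gamma=\gamma(d)>0$ with the following property. Suppose that $V$ is stationary, has mean zero and unit range of dependence, and almost surely satisfies $\operatorname{div}V=0$ and $\|V\|_{C^{1,1}}\le L$. Then there are a constant $C_L=C_L(d,L)$ and a random variable $T_0\ge1$, with $\E[\exp(T_0^\gamma)]\le C_L$, such that
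\[
\sup_{[0,T]\times B_T}|u^\varepsilon-\overline u|\le C_L\Lip(u_0)\,T^{1/2-\gamma}\varepsilon^{1/2+\gamma}
\]
for every Lipschitz $u_0$, every $\varepsilon>0$ and every $T\ge\varepsilon T_0$.
\end{mainthm}

The integrability of $T_0$ is also stronger than in~\cite{C1,C2}, where $\E[\exp(c\log^{3/2}T_0)]$ is bounded.

It was pointed out in~\cite{C2} that a better exponent would require progress on first-passage percolation. Our argument applies to that model too. Give the edges of $\Z^d$ i.i.d.\ weights $t_e\ge0$, let $T(x,y)$ be the least weight of a path from $x$ to $y$, and let $\mu(x)=\lim_n\E[T(0,nx)]/n$.

\begin{mainthm}\label{fpp}
Let $d\ge2$. Suppose that $\P[t_e=0]<p_c(\Z^d)$ and that $t_e$ has a finite exponential moment. Then, with $\gamma(d)$ as above and $K$ depending on $d$ and the law of $t_e$,
\[
\Var T(0,x)\le K|x|^{1-2\gamma}\quad\text{and}\quad0\le\E[T(0,x)]-\mu(x)\le K|x|^{1/2-\gamma}\qquad\text{for all }x\in\Z^d.
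\]
\end{mainthm}

The value of $\gamma$ given by the proof is very small. Kardar--Parisi--Zhang scaling suggests that, for $d=2$, every $\gamma<\frac16$ should work. We do not reach this range, and the optimal exponent remains open.

\subsection{Prior work}
Cardaliaguet--Nolen--Souganidis~\cite{CNS} and Xin--Yu~\cite{XY} homogenized the G equation in periodic flows. Stationary ergodic flows were treated by Nolen--Novikov~\cite{NN} in the plane and by Cardaliaguet--Souganidis~\cite{CS} in general. For coercive, level-set convex Hamiltonians with finite range of dependence, Armstrong--Cardaliaguet--Souganidis~\cite{ACS} obtained algebraic rates. Cooperman~\cite{C1} combined their approach with a controllability estimate to get a rate for the G equation. His second paper~\cite{C2} removes one logarithm and allows Lipschitz fields of small divergence. The estimates of~\cite{C1} are the starting point of our induction.

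These rates descend from the bounds of Kesten~\cite{Kesten} and Alexander~\cite{Alexander} in first-passage percolation. Kesten proved $\Var T(0,x)\le K|x|$ and asked for a smaller power. Benjamini--Kalai--Schramm~\cite{BKS} gained a factor $\log|x|$ by averaging over translations, and Damron--Kubota~\cite{DK} bounded the error in the mean by $K(|x|\log|x|)^{1/2}$; see~\cite{ADH} for a survey. Power savings have recently been obtained when the limit shape is curved. Basu--Sidoravicius--Sly~\cite{BSS} treated rotationally invariant planar models. Armstrong--Bou-Rabee~\cite{AB1} gave a simpler argument for rotationally invariant models in all dimensions, and in~\cite{AB2} treated lattice directions in which $\mu$ satisfies a nondegenerate $C^{2,\alpha}$ condition. As they note, this condition is not known for any weight distribution. Theorem~\ref{fpp} answers Kesten's question without it.

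Our proof shares its outline with~\cite{BSS,AB1}: it compares scales by means of independent slabs. As in~\cite{AB1}, the induction controls the mean together with the fluctuations, and the gain comes from a form of the averaging in~\cite{BKS}. Our treatment of the mean is a finite version of Alexander's convex hull argument. The new ingredients are an induction hypothesis weighted by the volumes of Macbeath regions~\cite{Macbeath}, which takes the place of curvature, and a variance recursion which loses no constant factor and needs no product structure inside a slab.

\subsection{Assumptions}
For $U\subseteq\R^d$, let $\cG(U)$ be the completed $\sigma$-algebra generated by $V|_U$. Unit range of dependence means that $\cG(U)$ and $\cG(U')$ are independent when $\dist(U,U')>1$. Stationarity means that all translates of $V$ have the same law. Until Section~\ref{results}, we use the assumptions of Theorem~\ref{main} only through the properties (P1)--(P3) in Section~\ref{initial}. Consequently, the theorem holds for any bounded Lipschitz field of unit range which is $\Z^d$-stationary and satisfies (P3).

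\subsection{Structure of the paper}
Section~\ref{convex} contains some elementary facts about convex cones. In Section~\ref{metric} we show that a suitable bound on the error in the passage time implies half of the same bound at large scales. The main step is Lemma~\ref{contraction}, which rests on a dichotomy. If pieces of a geodesic often have very little room to move, then the volume weight makes their variance small. Otherwise, we can slide the middle of the environment sideways at little cost, and this shows that the Efron--Stein inequality overestimates the variance by a fixed factor. Theorems~\ref{main} and~\ref{fpp} are deduced in Section~\ref{results}.

\subsection{Notation}
Constants $C,c>0$ depend only on $d$. Constants $C_L,c_L>0$ may also depend on $L$ and on the parameter $\delta$ of Section~\ref{hypothesis}, which is eventually fixed in terms of $d$. All of them may change from line to line. We put $D:=d+1$. The closed Euclidean ball of radius $R$ about the origin is $B_R$, and $[x]\in\Z^d$ is defined by $x\in[x]+[-\frac12,\frac12)^d$. We write $\|\cdot\|_q$ for the $L^q(\P)$ norm and $\sd$ for the standard deviation.

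\section{Convexity estimates}\label{convex}
Fix a convex, positively $1$-homogeneous function $\mu$ on $\R^d$ which is positive away from the origin. Write points of $\R^D$ as $a=(a_x,a_t)\in\R^d\times\R$. The cone
\[
\mathcal C:=\{a\mid a_t\ge\mu(a_x)\}
\]
defines a partial order: $a\preceq b$ if $b-a\in\mathcal C$. Put
\[
e:=(0,1),\qquad\hat x:=(x,\mu(x)),\qquad h(a):=a_t-\mu(a_x).
\]
If $a\in\mathcal C$, then $h(a)e\preceq a$ and $\hat{a_x}\preceq a$. The order interval $[0,a]$ is the Macbeath region of $\mathcal C$ centered at $a/2$. Its normalized volume $\vol(a):=|[0,a]|/|[0,e]|$ is monotone in $a$ and homogeneous of degree $D$.

In this section we assume $h(a)>0$. We then have norms on $\R^D$ and $\R^d$ given by
\[
|b|_a:=\min\{\lambda\ge0\mid-\lambda a\preceq b\preceq\lambda a\},\qquad|x|_a:=\min_t|(x,t)|_a.
\]
Since $h(a)e\preceq a$,
\begin{equation}\label{norm-compare}
|x|_a\le\max(\mu(x),\mu(-x))/h(a).
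\end{equation}

\begin{defn}
For $z\in\R^d$, let $\Pi_z(a):=\{(x,y)\mid\hat{x-z}+\hat{y-x}\preceq a\}$. A set of pairs \emph{fits in} $a$ if it is contained in $\Pi_z(a)$ for some $z$. The \emph{defect} of a sequence of points is
\[
\dft(x_0,\dots,x_k):=\sum_{i=1}^k\mu(x_i-x_{i-1})-\mu(x_k-x_0)\ge0.
\]
\end{defn}

\begin{lem}\label{pairs}
\textup{(i)} If $(x,y)\in\Pi_z(a)$, then $\hat{y-x}\preceq a$ and $|x-z|_a,|y-z|_a\le1$. Moreover, every pair $(x',y')$ belongs to $\Pi_z(a+\dft(x,x',y',y)e)$.

\textup{(ii)} If $|x-z|_a\le1$ and $\hat{y-x}\preceq a$, then $(x,y)\in\Pi_{z-a_x}(3a)$.
\end{lem}
\begin{proof}
We have $0\preceq\hat{u+v}\preceq\hat u+\hat v$. This gives the first assertion of (i), and also
\[
\hat{x'-z}+\hat{y'-x'}\preceq\hat{x-z}+\hat{x'-x}+\hat{y'-x'}+\hat{y-y'}=\hat{x-z}+\hat{y-x}+\dft(x,x',y',y)e.
\]
For (ii), take $b\in[-a,a]$ with $b_x=x-z$. Then $\hat{x-z+a_x}\preceq b+a\preceq2a$.
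\end{proof}

\begin{lem}\label{volume}
\textup{(i)} If $h(a)\ge1$, then $\vol(a)\ge\lfloor a_t\rfloor\ge1$.

\textup{(ii)} If $0<\rho\le1$, $0\preceq b\preceq6a$ and $b\not\succeq\rho a$, then $\vol(b)\le7^D\rho\vol(a)$.
\end{lem}
\begin{proof}
For (i), the sets $[0,e]+t(a-e)$, $0\le t\le1$, lie in $[0,a]$, and we can choose $\lfloor a_t\rfloor$ of them with disjoint interiors. For (ii), the sets $[0,b]+k\rho a$, for integers $0\le k\le1/\rho$, lie in $[0,7a]$. They are disjoint, since a common point of two of them would give $b\succeq\rho a$.
\end{proof}

\begin{lem}\label{cells}
For $0<\rho\le1$, the set $\Pi_z(a)$ has a Borel partition into at most $(5/\rho)^{2D}$ sets, called \emph{$\rho$-cells}, such that any two pairs $(x,y),(x',y')$ in one cell satisfy
\[
|\hat{x-z}-\hat{x'-z}|_a\le\rho,\qquad|\hat{y-x}-\hat{y'-x'}|_a\le\rho.
\]
The cell containing $(x,y)$ fits in $\hat{y-x}+3\rho a$.
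\end{lem}
\begin{proof}
The unit ball of any norm on $\R^D$ is covered by $(5/\rho)^D$ balls of radius $\rho/2$, which gives the partition. Let $z':=x-\rho a_x$. The vector $\hat{x'-z}-\hat{x-z}+\rho a$ lies in $[0,2\rho a]$ and has spatial part $x'-z'$. So $\hat{x'-z'}\preceq2\rho a$, while $\hat{y'-x'}\preceq\hat{y-x}+\rho a$.
\end{proof}

The last lemma will show that most pieces of a nearly optimal path are small in every direction.

\begin{lem}\label{sum}
If $b_1,\dots,b_n\in\mathcal C$, then $\sum_j|b_j|_a\le D\,|\sum_jb_j|_a$.
\end{lem}
\begin{proof}
Let $\mathcal L$ be the set of linear functionals $\ell$ which are nonnegative on $\mathcal C$ and have $\ell(a)=1$. It is compact, it spans the dual space, and $|b|_a=\max_{\mathcal L}|\ell(b)|$. As in Auerbach's lemma, choose $\ell_1,\dots,\ell_D\in\mathcal L$ maximizing the absolute value of the determinant. By Cramer's rule, each $\ell\in\mathcal L$ is a combination of these with coefficients in $[-1,1]$. Hence $|b_j|_a\le\sum_k\ell_k(b_j)$, and we sum over $j$.
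\end{proof}

\section{The metric problem}\label{metric}
A \emph{controlled path} is a Lipschitz curve $X$ with $|\dot X+V(X)|\le1$ almost everywhere. (The opposite sign of $V$ is used in~\cite{C1}; the assumptions are invariant under this change.) Let $\mathcal R_t(x)$ be the set of positions at time $t$ of controlled paths started at $x$, and let
\[
\theta(x,y):=\inf\{t\ge0\mid y\in\mathcal R_t(x)\}
\]
be the first passage time.

\subsection{Controllability and an initial rate}\label{initial}
We quote three estimates.

\begin{thm}[Cooperman~{\cite[Section 3]{C1}}]\label{cooperman}
The limit $\mu(v):=\lim_{t\to\infty}\E[\theta(0,tv)]/t$ exists, and
\begin{align*}
&\P\Big[\sup_{x,y\in B_R}\big(\theta(x,y)-C_L(1+|x-y|)\big)>\lambda\Big]\le C_LR^de^{-c_L\lambda}&&(R\ge1,\ \lambda>0),\\
&\P\big[|\theta(0,v)-\E[\theta(0,v)]|>\lambda\big]\le C_L\exp(-c_L\lambda^{1/2}|v|^{-1/4})&&(\lambda\ge C_L+C_L|v|^{1/2}\log^2|v|),\\
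&0\le\E[\theta(0,v)]-\mu(v)\le C_L|v|^{1/2}\log^3|v|&&(|v|\ge C_L).
\end{align*}
\end{thm}

Write $\xi(x,y):=\theta(x,y)-\mu(y-x)$ for the error. The rest of Section~\ref{metric} uses only the following properties.
\begin{itemize}
\item[(P1)] The function $\theta\ge0$ satisfies the triangle inequality. Any two points are joined by a \emph{geodesic}. Geodesics are continuous curves along which $\theta$ is additive, and their subarcs are geodesics.
\item[(P2)] For closed $U$ there is a $\cG(U)$-measurable function $\theta^U\ge\theta$, with equality at $(x,y)$ if a geodesic from $x$ to $y$ lies in $U$. The joint law of $\theta$ and the $\theta^U$ is invariant under simultaneous translations of $x,y,U$ by $\Z^d$. The $\sigma$-algebras $\cG(U)$ increase with $U$, and $\cG(U),\cG(U')$ are independent if $\dist(U,U')>C_L$.
\item[(P3)] The function $\mu$ is convex and positively $1$-homogeneous, with $c_L|v|\le\mu(v)\le C_L|v|$. For $R\ge1$ and $\lambda>0$,
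\[
\P\Big[\sup_{x,y\in B_R}\frac{|\xi(x,y)|}{(1+|x-y|)^{1/2}}>\lambda\Big]\le C_LR^{2d}\exp(-c_L\lambda^{1/3}).
\]
\end{itemize}
For the G equation, geodesics are time-optimal controlled paths, which exist by compactness, and $\theta^U$ is the passage time along controlled paths in $U$. The properties of $\mu$ follow from subadditivity, the speed limit $L+1$, and the first estimate of Theorem~\ref{cooperman}. For $\lambda\ge C_L\log^3(2R)$, the tail bound in (P3) follows by applying the last two estimates to all pairs of lattice points, and the first to short pairs and to rounding errors. For smaller $\lambda$, suitable constants make it trivial.

\subsection{The induction hypothesis}\label{hypothesis}
Let $\delta$ be a negative integer power of $4$, to be chosen small in terms of $d$, and set
\[
\alpha:=\tfrac12-2D\delta,\qquad q:=8D/\delta.
\]
We always assume $D\delta\le10^{-4}$. A \emph{gauge} is a function $\sigma\colon[1,\infty)\to[1,\infty)$ such that
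\[
M^\alpha\sigma(r)\le\sigma(Mr)\le M^{1/2}\sigma(r)\qquad(M,r\ge1).
\]

\begin{defn}
Given a gauge $\sigma$, a triple $(r,a,s)$ with $r\ge1$ and $h(a)\ge1$ is \emph{admissible} if
\[
\sigma(r)\vol(a)^\delta\le s\le h(a).
\]
Let $\cE_z(r,a):=\sup\{|\xi(x,y)|\mid(x,y)\in\Pi_z(a),\ \mu(y-x)\le2r\}$. The gauge is \emph{valid} if $\|\cE_z(r,a)\|_q\le s$ for every admissible triple and every $z$.
\end{defn}

If $(r,a,s)$ is admissible, then $s\ge r^\alpha$, and
\begin{equation}\label{scaling}
(r/M,\ \lambda a,\ M^{-\alpha}\lambda^{D\delta}s)\text{ is admissible for }1\le M\le r\text{ and }\lambda\ge1.
\end{equation}
Our goal is the following self-improvement.

\begin{prop}\label{bootstrap}
There are $\delta=\delta(d)$ and $r_0=r_0(d,L)$ such that, for every valid gauge, $\|\cE_z(r,a)\|_q\le s/4$ for all $z$ and all admissible triples with $r\ge r_0$.
\end{prop}

Until the end of Section~\ref{bias-section}, we fix a valid gauge $\sigma$. We say that $r$ is \emph{large} if it exceeds a threshold depending on $d,L,\delta$. No constant or threshold depends on $\sigma$.

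Given $r$, let $R:=r^{2/\delta}$ and let $\Omega_r$ be the event that
\[
|\xi(x,y)|\le r^{0.01}(1+\mu(y-x))^{1/2}\qquad\text{for all }x,y\in B_{2R}.
\]
By (P3), $\P[\Omega_r^c]\le\exp(-r^{0.003})$ for large $r$. If $x',y'$ lie in this order on a geodesic from $x$ to $y$, then
\begin{equation}\label{defect}
\dft(x,x',y',y)=\xi(x,y)-\xi(x,x')-\xi(x',y')-\xi(y',y).
\end{equation}
We call the supremum of this quantity over $x',y'$ the \emph{defect of the geodesic}. For large $r$,
\begin{equation}\label{crude}
\text{on $\Omega_r$, geodesics with $x\in B_{3R/2}$ and $\mu(y-x)\le2r$ have defect at most $r^{0.52}$.}
\end{equation}
Indeed, $\theta(x',y')\le\theta(x,y)\le3r$ forces $\mu(y'-x')\le4r$ whenever $x',y'\in B_{2R}$. By continuity the geodesic stays in $B_{2R}$, and we apply~\eqref{defect}.

When working in $\Pi_z(a)$, we may assume by (P2) that $[z]=0$. If $(r,a,s)$ is admissible and $s\le r$, then $a_t\le2r^{1/\delta}$ by Lemma~\ref{volume}(i). Hence, for large $r$, all points with $|x-z|_a\le r$ lie in $B_{R/2}$. We use this without comment.

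\begin{lem}\label{confinement}
Let $(r,a,s)$ be admissible, with $r$ large and $s\le r$, and let $\Lambda_0:=10^4\le\Lambda\le r$. Outside an event of probability $2\Lambda^{-q/2}$, every geodesic joining a pair $(x,y)\in\Pi_z(a)$ with $\mu(y-x)\le3r/2$ has defect at most $\Lambda s$. In that case, all ordered pairs of points on it lie in $\Pi_z(2\Lambda a)$.
\end{lem}
\begin{proof}
Work on $\Omega_r$. By~\eqref{crude}, the supremum of the defects is finite, and ordered pairs on these geodesics have $\mu(y'-x')\le2r$. Suppose the supremum lies in $(\lambda s,2\lambda s]$, where $\lambda\ge1$. By Lemma~\ref{pairs}(i), all these pairs lie in $\Pi_z(3\lambda a)$, so~\eqref{defect} gives $4\cE_z(r,3\lambda a)>\lambda s$. By~\eqref{scaling} and Markov's inequality, this has probability at most $(5\lambda^{-3/4})^q$. The sum over $\lambda=2^k\Lambda$, $k\ge0$, is at most $\Lambda^{-q/2}$, and so is $\P[\Omega_r^c]$. The last assertion follows from Lemma~\ref{pairs}(i).
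\end{proof}

\subsection{Slabs and chains}
Fix $p\in\R^d$ with $\max\{p\cdot v\mid\mu(v)=1\}=1$. All estimates will be uniform in $p$. The \emph{excess}
\[
\ex(a):=a_t-p\cdot a_x\ge h(a)
\]
is linear and monotone in $a$. The excess of a pair $(x,y)$ is $\ex(\hat{y-x})\ge0$. The excess of an ordered pair on a geodesic is at most the excess of the endpoints plus the defect of the geodesic.

Given $r$, call a pair $(x,y)$ \emph{aligned} if $x,y\in B_R$, if $r^{0.9}\le p\cdot(y-x)\le r$, and if its excess is at most $r^{0.58}$. For such pairs we can replace $\theta$ by a quantity which depends only on the slab between $x$ and $y$.

\begin{lem}\label{slab}
For large $r$ there is a $\Z^d$-stationary random function $\tau(x,y)\in[0,3r]$, depending on $x,y$ only through $[x],[y]$, such that:
\begin{enumerate}
\item[(i)] $\tau(x,y)$ is measurable with respect to $\cG(\{w\mid p\cdot x+r^{1/2}\le p\cdot w\le p\cdot y-r^{1/2}\})$;
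\item[(ii)] the supremum of $|\tau(x+w,y+w)-\theta(x,y)|$, over aligned pairs and $|w|\le\sqrt d$, is at most $r^{1/3}$ on $\Omega_r$ and has $L^q$ norm at most $2r^{1/3}$.
\end{enumerate}
\end{lem}
\begin{proof}
For $x,y\in\Z^d$, let $U:=\{w\mid p\cdot x+2r^{1/2}\le p\cdot w\le p\cdot y-2r^{1/2}\}$, and let $\tau(x,y)$ be the smaller of $3r$ and
\[
\inf\big\{\mu(x'-x)+\theta^U(x',y')+\mu(y-y')\bigm|\mu(x'-x)\le r^{0.6},\ \mu(y-y')\le r^{0.6}\big\}.
\]
Extend $\tau$ by rounding. Then (i) holds.

Work on $\Omega_r$, and let $(x,y)$ be a lattice pair within distance $C$ of an aligned pair. The triangle inequality gives $\tau\ge\theta-4r^{0.31}$ at $(x,y)$. For the opposite bound, take a geodesic from $x$ to $y$. Let $x'$ be its last point with $\mu(x'-x)\le r^{0.6}$, and $y'$ the first subsequent point with $\mu(y-y')\le r^{0.6}$. If $w$ lies between them, then $\mu(w-x),\mu(y-w)\ge r^{0.6}$, while $(x,w)$ and $(w,y)$ have excess at most $2r^{0.58}$ by~\eqref{crude}. So $w\in U$. Thus $\theta^U(x',y')=\theta(x',y')$, and $\tau\le\theta+4r^{0.31}$ at $(x,y)$. Rounding changes $\theta$ by at most $C_Lr^{0.01}$. Finally, the contribution of $\Omega_r^c$ to the $L^q$ norm is negligible, by (P3) and H\"older's inequality.
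\end{proof}

Conditioning a passage time on the environment outside a slab leads to the following class of random variables.

\begin{defn}
Let $(r,a,s)$ be admissible. A \emph{crossing problem with data $(r,a,s)$} is a random variable
\[
Y=\min_{(x,y)\in\Gamma}\big(F(x,y)+\theta(x,y)\big),
\]
where $\Gamma$ is a finite nonempty set of pairs which fits in $a$, all of its pairs have $p\cdot x=t_0$ and $p\cdot y=t_0+r$ for one number $t_0$, and $\Gamma$ and $F\colon\Gamma\to\R$ are deterministic. It is \emph{narrow} if $\ex(a)\le r^{0.55}$.
\end{defn}

Fix a narrow crossing problem with $r$ large and $\Gamma\subseteq\Pi_z(a)$. Note that $s\le r^{0.55}$. Since $Y$ is within $\cE_z(r,a)$ of a constant,
\begin{equation}\label{trivial}
\sd Y\le s.
\end{equation}
Let $M\le r^{0.01}$ be a positive integer, let $\Lambda_0\le\Lambda\le r^{0.01}$, and put
\[
A:=2\Lambda a,\qquad H_i:=\{w\mid p\cdot w=t_0+ir/M\}.
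\]
A \emph{route} is a sequence $x_0,\dots,x_M$ with $x_i\in H_i$ and $(x_0,x_M)\in\Gamma$, all of whose \emph{steps} $(x_{i-1},x_i)$ are aligned. Its \emph{cost} is $F(x_0,x_M)+\sum_i\tau(x_{i-1},x_i)$. A \emph{chain} is a route such that
\begin{equation}\label{chain}
\dft(x_i,x_j,x_k,x_l)\le\Lambda\Big(\frac{l-i}M\Big)^\alpha s\qquad\text{for all }i\le j\le k\le l.
\end{equation}
All ordered pairs of points of a chain lie in $\Pi_z(A)$. For a nonempty deterministic set $S$ of chains, let $Y_S$ be the least cost of a chain in $S$. Let $Y^*$ be the least cost of any chain. These minima are attained, because the cost takes finitely many values.

Let $\cG_i$ be the $\sigma$-algebra of the set where $p\cdot w-t_0$ lies in $[(i-1)r/M+r^{1/2}/2,\ ir/M-r^{1/2}/2]$. These $\sigma$-algebras are independent. The restriction $\tau_i$ of $\tau$ to the aligned pairs in $H_{i-1}\times H_i$ is a finite-dimensional $\cG_i$-measurable random vector. For a function $X$ of $\tau_1,\dots,\tau_M$, let $\E_iX$ be its average over $\tau_i$ alone, and put $\Delta_iX:=X-\E_iX$.

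\begin{lem}\label{chains}
\textup{(i)} We have $\P[|Y-Y^*|>Mr^{1/3}]\le4M\Lambda^{-q/2}$ and $\|Y-Y^*\|_q\le CMs$.

\textup{(ii)} There is a function $W_i$ of $\tau_i$ such that $|\Delta_iY_S|\le W_i$ for all $S$, and $\|W_i\|_q\le C\Lambda^{D\delta}M^{-\alpha}s$.

\textup{(iii)} If the values of $\tau_k$, $k\ne i$, are fixed, then $Y_S=\min_{\Gamma'}(F'+\tau)$, where $\Gamma'$ is a finite set of $i$th steps of chains in $S$ and $F'$ does not depend on $\tau_i$. For fixed $F'$, this random variable is within $2r^{1/3}$ in $L^2$ of $\min_{\Gamma'}(F'+\theta)$.
\end{lem}
\begin{proof}
On $\Omega_r$, every route costs at least $Y-Mr^{1/3}$, by the triangle inequality. Conversely, take a geodesic for an optimal pair $(x_0,x_M)$, and let $x_i$ be its first point on $H_i$, for $0<i<M$. On the event of Lemma~\ref{confinement}, all pairs $(x_i,x_l)$ with $i\le l$ lie in $\Pi_z(A)$ and so have excess at most $2r^{0.56}$. Thus the sequence is a route. By~\eqref{defect}, the left side of~\eqref{chain} is at most $4\cE_z(mr/M,A)$, where $m=l-i\ge1$. For each $m$, this exceeds the right side with probability at most $\Lambda^{-q/2}$, by~\eqref{scaling}. This proves the first bound in (i). The second follows from Lemma~\ref{slab}(ii), using the chain on the straight segment from $x_0$ to $x_M$.

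For (ii), let $w_i$ be the supremum of $|\tau(x,y)-\mu(y-x)|$ over the $i$th steps of chains. Then $Y_S$ is within $w_i$ of a function of the other $\tau_k$. Take $W_i:=w_i+\E[w_i]$, and apply~\eqref{scaling} and Lemma~\ref{slab}(ii). For (iii), group the chains in $S$ according to $([x_{i-1}],[x_i])$, choose one step from each group, and let $F'$ be the least value of the remaining terms of the cost in that group.
\end{proof}

We use two standard inequalities for martingale differences $d_i$ with $\sum_i\E[d_i^2\mid\mathcal F_{i-1}]\le w$ almost surely:
\begin{align}
\Big\|\sum d_i\Big\|_4&\le Cw^{1/2}+C\Big(\sum\|d_i\|_4^4\Big)^{1/4},\label{rosenthal}\\
\P\Big[\Big|\sum d_i\Big|>t\Big]&\le2\exp\Big(-\frac{t^2}{2w+2ut}\Big)+\sum\P[|d_i|>u]\qquad(t,u>0).\label{freedman}
\end{align}
The first is Burkholder's~\cite{Burkholder}. The second is Freedman's inequality~\cite{Freedman}, applied to the supermartingale differences $\pm d_i\mathbf 1_{\pm d_i\le u}$. For the Doob martingale of $X$, we have $d_i=\E[\Delta_iX\mid\tau_1,\dots,\tau_i]$, so we may take $w=\sum_i\|\E_i(\Delta_iX)^2\|_\infty$.

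\subsection{Random fluctuations in first passage time}
We first show that the trivial bound~\eqref{trivial} can be improved repeatedly.

\begin{lem}\label{contraction}
If $\delta$ is small in terms of $d$, there is $\Theta=\Theta(\delta)$ with the following property. Let $\kappa\in[\delta^2,1]$, and let $Y$ be a narrow crossing problem with data $(r,a,s)$ and $r$ large. Suppose that $\sd Y'\le\kappa s'$ for every crossing problem $Y'$ with the same $p$ whose data $(r',a',s')$ satisfy $r/\Theta\le r'\le r$ and $a'\preceq\Theta a$. Then $\sd Y\le(1-\delta)\kappa s$.
\end{lem}
\begin{proof}
Suppose that $\sd Y>(1-\delta)\kappa s$. We write $o(1)$ for a quantity which, for large $r$, is bounded by a function of $d$ and $\delta$ tending to zero with $\delta$. Take $\Lambda=\Lambda_0$. We use chains with $M=Q^8$ steps, and $\rho$-cells, for two choices of parameters:
\[
\text{(I)}\quad Q=Q_1:=\delta^{-10},\quad\rho=\rho_1:=2^{-1/\sqrt\delta};\qquad\qquad\text{(II)}\quad Q=\rho_1^{-10},\quad\rho=1/Q.
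\]
Let $\Theta$ be the value of $M$ in (II). In both cases $Q\ge\delta^{-10}$ is a power of two and $\log M\le C\delta^{-1/2}$. Therefore $M^{1/2-\alpha}=1+o(1)$, and $2^{-q}$ is smaller than any fixed power of $1/M$.

\emph{Step 1. A soft minimum.} This step applies to both choices. Divide each chain into $Q$ \emph{legs} of $M/Q$ consecutive steps. Call two chains equivalent if, for every $j$, the endpoint pairs of their $j$th legs lie in the same $\rho$-cell of $\Pi_z(A)$. By Lemma~\ref{cells}, the number $N$ of equivalence classes satisfies $\log(2N)\le Q^{5/4}$. With $S$ ranging over the classes, define
\[
\beta:=Q^2/s,\qquad Z:=-\beta^{-1}\log\sum_Se^{-\beta Y_S},\qquad\pi_S:=e^{-\beta(Y_S-Z)}.
\]
Then $\sum_S\pi_S=1$ and $|Z-Y^*|\le Q^{-3/4}s$. By Lemma~\ref{chains}(i) and H\"older's inequality,
\begin{equation}\label{YZ}
\|Y-Z\|_4\le Q^{-1/2}s\le\delta^5s.
\end{equation}
Lemma~\ref{chains}(ii) gives $\|W_i\|_q\le CQ^{-4}s$. Lemma~\ref{chains}(iii), \eqref{scaling} and our hypothesis give $\E_i(\Delta_iY^*)^2\le C\kappa^2s^2/M$. Applying~\eqref{rosenthal} to $Y^*$, we get
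\begin{equation}\label{fourth}
\|Z-\E[Z]\|_4\le C\kappa s.
\end{equation}

Let $\pi^i_S$ be the weights obtained by replacing every $Y_S$ by $\E_iY_S$ in the definitions above. They do not depend on $\tau_i$. As a function of $(Y_S)_S$, the soft minimum $Z$ has gradient $\pi$, and its second derivative in a direction $u$ is at most $\beta\max_Su_S^2$ in absolute value. Taylor expansion about $(\E_iY_S)_S$ gives
\begin{equation}\label{chain-rule}
\Delta_iZ=\sum_S\pi^i_S\,\Delta_iY_S+\err_i,\qquad\|\err_i\|_2\le\beta\|W_i\|_4^2\le CQ^{-6}s.
\end{equation}
Also $\pi_S\ge e^{-2\beta W_i}\pi_S^i$, so
\begin{equation}\label{weights}
\E\Big[\sum_S|\pi_S-\pi^i_S|\Big]\le CQ^{-2}.
\end{equation}

Choose one chain in each class $S$, let $v_j$ be the displacement of its $j$th leg, and put
\[
b_j=b_j(S):=\hat{v_j}+\Lambda Q^{-\alpha}se+3\rho A\preceq5A,\qquad s_j=s_j(S):=M^{-\alpha}\Big(\frac{\vol(b_j)}{\vol(a)}\Big)^\delta s.
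\]
By Lemma~\ref{cells}, Lemma~\ref{pairs}(i) and~\eqref{chain}, the set of all steps in $j$th legs of chains in $S$ fits in $b_j$. Moreover $s_j\le C^\delta M^{-\alpha}s\le h(b_j)$, so $(r/M,b_j,s_j)$ is admissible. If step $i$ belongs to leg $j$, Lemma~\ref{chains}(iii) and our hypothesis therefore give
\[
\E_i(\Delta_iY_S)^2\le(\kappa s_j+2r^{1/3})^2.
\]
Say that $S$ is \emph{thin at $j$} if $b_j\not\succeq5\rho A$. In that case $s_j\le(C\rho)^\delta M^{-\alpha}s$, by Lemma~\ref{volume}(ii). Let $\vartheta_j$ be the expected total $\pi$-weight of the classes thin at $j$. By~\eqref{chain-rule}, Jensen's inequality and~\eqref{weights},
\begin{equation}\label{influence}
\|\Delta_iZ\|_2\le C^\delta M^{-\alpha}\big(1-(1-\rho^{2\delta})\vartheta_j\big)^{1/2}\kappa s+CQ^{-5}s.
\end{equation}

\emph{Step 2. Thin legs are rare.} Use choice (I), for which $1-\rho^{2\delta}\ge\sqrt\delta$. Let $\overline\vartheta$ be the average of the $\vartheta_j$. The Efron--Stein inequality~\cite{ES} states that $\Var Z\le\sum_i\|\Delta_iZ\|_2^2$. Together with~\eqref{YZ}, \eqref{influence} and the assumed lower bound on $\sd Y$, it yields
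\[
1-2\delta\le C^\delta M^{2D\delta}(1-\sqrt\delta\,\overline\vartheta)^{1/2}.
\]
Since $M=\delta^{-80}$, we obtain $\overline\vartheta\le C\sqrt\delta\log(1/\delta)=o(1)$. Fix $j_-\le Q_1/4$ and $j_+>3Q_1/4$ with $\vartheta_{j_-}+\vartheta_{j_+}=o(1)$.

With probability $1-o(1)$, some class $S$ which is thin at neither index has $\pi_S\ge1/(2N)$, and hence $Y_S\le Z+Q_1^{-3/4}s$. Take an optimal chain in $S$. Let $y_0,y_5$ be its endpoints, and let $(y_1,y_2)$ and $(y_3,y_4)$ be the endpoints of its legs $j_-$ and $j_+$. By~\eqref{YZ}, Lemma~\ref{slab} and the triangle inequality, with probability $1-o(1)$,
\begin{equation}\label{near-optimal}
F(y_0,y_5)+\sum_{l=1}^5\theta(y_{l-1},y_l)\le Y+\delta^3s.
\end{equation}
Since $S$ is not thin at $j_\pm$, Lemma~\ref{cells} also gives
\begin{equation}\label{thick}
\hat{y_2-y_1}+\Lambda Q_1^{-\alpha}se\succeq\rho_1A,\qquad\hat{y_4-y_3}+\Lambda Q_1^{-\alpha}se\succeq\rho_1A.
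\end{equation}

\emph{Step 3. Sliding the middle slabs.} From now on $Q,M,H_i,\tau_i,Z$ and the classes refer to choice (II). Its hyperplanes include those of (I). Let $I$ be the deterministic set of indices $i$ with $j_-M/Q_1<i\le(j_+-1)M/Q_1$. These index the slabs between $y_2$ and $y_3$, and $|I|\ge M/2$.

Because $d\ge2$, there is $\zeta_0$ with $p\cdot\zeta_0=0$ and $|\zeta_0|_A=1$. Let $\zeta$ range over the vectors $n\rho_1^2\zeta_0$, for $n=1,\dots,1/\rho_1$. Put $\tau_i^\zeta(x,y):=\tau(x+[\zeta],y+[\zeta])$, with the same domain as $\tau_i$. This vector has the law of $\tau_i$, and it is $\cG_i$-measurable since $|p\cdot[\zeta]|\le C_L$. For a function $X$ of $\tau_1,\dots,\tau_M$, let $X^\zeta$ be obtained by substituting $\tau_i^\zeta$ for $\tau_i$ for all $i\in I$. By independence, this substitution preserves joint laws. We claim that, uniformly in $\zeta$,
\begin{equation}\label{slide}
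\|Z^\zeta-Z\|_2=o(1)\kappa s.
\end{equation}

Choose $t$ with $|(\zeta,t)|_A\le\rho_1$. Subtract $(\zeta,t)$ from the first vector in~\eqref{thick} and add it to the second. Both results lie in $[0,3A]$. Adding their last coordinates, we see that
\[
\mu(y_2-\zeta-y_1)+\mu(y_4-y_3+\zeta)\le\mu(y_2-y_1)+\mu(y_4-y_3)+2\Lambda Q_1^{-\alpha}s.
\]
By Lemma~\ref{pairs}(ii), the pairs $(y_1,y_2)$, $(y_3,y_4)$, $(y_1,y_2-\zeta)$ and $(y_3-\zeta,y_4)$ lie in $\Pi_{z-3A_x}(9A)$. Their excess is at most $Cr^{0.55}$. Hence
\[
\theta(y_1,y_2-\zeta)+\theta(y_3-\zeta,y_4)-\theta(y_1,y_2)-\theta(y_3,y_4)\le2\Lambda Q_1^{-\alpha}s+4\cE_{z-3A_x}(r/Q_1,9A).
\]
By~\eqref{scaling}, the right side has $L^q$ norm at most $C\delta^4s$. So it is at most $\delta^3s$ with probability $1-o(1)$.

Now take geodesics for the five pairs
\[
(y_0,y_1),\quad(y_1,y_2-\zeta),\quad(y_2,y_3),\quad(y_3-\zeta,y_4),\quad(y_4,y_5).
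\]
Cut each at its first visits to the intermediate hyperplanes $H_i$, and translate the points of the third by $-\zeta$. On $\Omega_r$, the resulting points form a route, by~\eqref{crude}. Let $\widetilde Y$ denote the least cost of a route. In $\widetilde Y^\zeta$, the substitution undoes the translation up to rounding. So Lemma~\ref{slab}(ii) and~\eqref{near-optimal} show that $\widetilde Y^\zeta\le Y+3\delta^3s$ with probability $1-o(1)$.

On the other hand, $\widetilde Y\ge Y-Mr^{1/3}$ on $\Omega_r$. By~\eqref{YZ}, we have $Z\le\widetilde Y+\delta^3s$ with probability $1-o(1)$, and the event $Z^\zeta\le\widetilde Y^\zeta+\delta^3s$ has the same probability. Using~\eqref{YZ} once more,
\[
\P[Z^\zeta-Z>5\delta^3s]=o(1).
\]
The difference $Z^\zeta-Z$ has mean zero, and its $L^4$ norm is at most $C\kappa s$ by~\eqref{fourth}. As $\delta^3\le\delta\kappa$, it follows that $\|Z^\zeta-Z\|_1=2\E[(Z^\zeta-Z)_+]=o(1)\kappa s$. Interpolation between $L^1$ and $L^4$ proves~\eqref{slide}.

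\emph{Step 4. Averaging the first-order terms.} Put $P_iX:=\E[X\mid\cG_i]-\E[X]$, and let $\overline Z$ be the average of the $Z^\zeta$. We show that
\begin{equation}\label{first-order}
\sum_{i\in I}\|P_i\overline Z\|_2^2\le C\rho_1s^2.
\end{equation}

Say that a class $S$ is \emph{small at $j$} if $|b_j(S)|_A\le\rho_1^3$. The defect of the sequence of all $Q+1$ leg endpoints of a chain is a sum of three-point defects, one for each dyadic bisection. By~\eqref{chain}, it is at most $\sum_{2^n<Q}2^n\Lambda2^{-n\alpha}s\le CQ^{1-\alpha}s$. Since $\rho=1/Q$, it follows that $\sum_jb_j\preceq CQ^{1-\alpha}A$. By Lemma~\ref{sum},
\begin{equation}\label{mostly-small}
\text{each class is small at all but a fraction $CQ^{-\alpha}\rho_1^{-3}\le\rho_1$ of the indices $j$.}
\end{equation}

Fix $i\in I$, belonging to leg $j$. Fix a class $S$ and values of $\tau_k$, $k\ne i$, and let $F'$ and $\Gamma'\subseteq\Pi_{z'}(b_j)$ be as in Lemma~\ref{chains}(iii). By Lemma~\ref{slab}(ii), the value of $Y_S$ at $\tau_i^\zeta$ is within $2r^{1/3}$ in $L^2$ of
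\[
X_\zeta:=\min_{(x,y)\in\Gamma'}\big(F'(x,y)+\theta(x+\zeta,y+\zeta)\big).
\]
With $m:=\min_{\Gamma'}(F'(x,y)+\mu(y-x))$, validity of the gauge gives $\|X_\zeta-m\|_q\le s_j\le CM^{-1/2}s$. So the average $\overline X$ of the $X_\zeta$ always satisfies $\Var\overline X\le Cs^2/M$.

Suppose that $S$ is small at $j$, and let $U_\zeta:=\{w\mid|w-z'-\zeta|_A\le\rho_1^2/4\}$. By~\eqref{norm-compare}, these sets are at mutual Euclidean distance at least $c_L\rho_1^2s$, so their $\sigma$-algebras are independent for large $r$. Apply Lemma~\ref{confinement} to $(r/M,b_j,s_j)$. As $2\Lambda b_j\preceq\frac14\rho_1^2A$, the geodesics for the pairs in the definition of $X_\zeta$ stay in $U_\zeta$, except with probability $2\Lambda^{-q/2}$. Define $X'_\zeta$ by replacing $\theta$ with $\theta^{U_\zeta}$ in $X_\zeta$ and truncating the result to $[m-2s_j,m+2s_j]$. Then $\P[X'_\zeta\ne X_\zeta]\le2^{1-q}$, so $\|X'_\zeta-X_\zeta\|_2\le C2^{-q/4}s_j$. The $1/\rho_1$ variables $X_\zeta'$ are independent. Therefore, in this case,
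\[
\Var\overline X\le C\rho_1s^2/M.
\]

To combine these bounds, write $P_iZ=g_i(\tau_i)$. The deterministic function $g_i$ is obtained by integrating $\Delta_iZ$ over $\tau_k$, $k\ne i$, and $P_iZ^\zeta=g_i(\tau_i^\zeta)$. Insert~\eqref{chain-rule} and average over $\zeta$. Since $\pi^i$ does not depend on $\tau_i$, Jensen's inequality gives
\[
\|P_i\overline Z\|_2^2\le\frac{Cs^2}M\Big(\rho_1+\E\Big[\sum_{S\text{ not small at }j}\pi^i_S\Big]\Big)+CQ^{-12}s^2.
\]
Replace $\pi^i$ by $\pi$ using~\eqref{weights}, sum over $i$, and apply~\eqref{mostly-small}. This proves~\eqref{first-order}.

\emph{Step 5. Conclusion.} By independence, $\sum_i\|P_iX\|_2^2\le\|X\|_2^2$ for every $X$. Since $\rho_1=o(1)\delta^4$, \eqref{slide} and~\eqref{first-order} imply
\[
\sum_{i\in I}\|P_iZ\|_2^2=o(1)\kappa^2s^2.
\]
For every $i$, \eqref{influence} gives $\|P_iZ\|_2^2\le\|\Delta_iZ\|_2^2\le(1+o(1))\kappa^2s^2/M$. Let $Z-\E[Z]=\sum_{J\ne\emptyset}Z_J$ be the orthogonal Hoeffding decomposition with respect to $\tau_1,\dots,\tau_M$ (see~\cite{ES}). Then $P_iZ=Z_{\{i\}}$ and $\sum_i\|\Delta_iZ\|_2^2=\sum_J|J|\,\|Z_J\|_2^2$. Using $|I|\ge M/2$, we conclude that
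\[
\Var Z\le\frac12\sum_i\|\Delta_iZ\|_2^2+\frac12\sum_i\|P_iZ\|_2^2\le\Big(\frac34+o(1)\Big)\kappa^2s^2.
\]
In view of~\eqref{YZ}, this contradicts $\sd Y>(1-\delta)\kappa s$ when $\delta$ is small.
\end{proof}

From now on, $\delta$ is small enough for Lemma~\ref{contraction}.

\begin{prop}\label{variance}
If $Y$ is a crossing problem with data $(r,a,s)$, where $r$ is large and $\ex(a)\le r^{0.54}$, then $\sd Y\le\delta^2s$.
\end{prop}
\begin{proof}
Choose $n=n(\delta)$ with $(1-\delta)^n\le\delta^2$. For $0\le k\le n$, consider the crossing problems $Y'$ whose data satisfy $\Theta^{k-n}r\le r'\le r$ and $a'\preceq\Theta^{n-k}a$. For large $r$ they are all narrow. They satisfy $\sd Y'\le\max(\delta^2,(1-\delta)^k)s'$, by induction on $k$: the case $k=0$ is~\eqref{trivial}, and the inductive step is Lemma~\ref{contraction}. Take $k=n$.
\end{proof}

Next we pass from the variance to the $L^q$ norm, for a single pair of points.

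\begin{prop}\label{concentration}
Suppose that $r=\mu(v)$ is large, that $(r,\hat v+se,s)$ is admissible, and that $s\le r^{0.52}$. Then $Y:=\theta(x,x+v)$ satisfies $\|Y-\E[Y]\|_q\le C\delta s$ for every $x$.
\end{prop}
\begin{proof}
Let $p$ be a subgradient of $\mu$ at $v$. Then $Y$ is a narrow crossing problem with $a=\hat v+se$ and $\ex(a)=s$. We claim that for each integer $N\ge1/\delta$ there is a constant $m_N$ with
\begin{equation}\label{tail}
\P[|Y-m_N|>2\delta^2Ns]\le3N^{-2q}.
\end{equation}
If $N>r^{0.001}$, then $\delta^2Ns\ge(Nr)^{1/2}$, and~\eqref{tail} follows from (P3) with $m_N=\mu(v)$.

Otherwise, use chains with $M=\Lambda=N^{10}$ and take $m_N=\E[Y^*]$. We have $\ex(A)\le2r^{0.53}\le(r/M)^{0.54}$. By Lemma~\ref{chains}(iii), \eqref{scaling} and Proposition~\ref{variance}, we can apply~\eqref{freedman} to $Y^*$ with
\[
w=M\big(\delta^2M^{-\alpha}(2\Lambda)^{D\delta}s+2r^{1/3}\big)^2\le C\delta^4N^{1/2}s^2,\qquad t=\delta^2Ns,\qquad u=\delta^2N^{-1/2}s.
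\]
Lemma~\ref{chains}(ii) gives $\|d_i\|_q\le CN^{-4.9}s\le CN^{-2.4}u$. Hence
\[
\P[|Y^*-m_N|>t]\le2\exp(-cN^{3/2})+N^{10}(CN^{-2.4})^q\le2N^{-2q},
\]
because $q\le CN$ and $\delta$ is small. Lemma~\ref{chains}(i) now gives~\eqref{tail}.

If $Y'$ is an independent copy of $Y$, then $\P[|Y-Y'|>4\delta^2Ns]\le6N^{-2q}$ for all integers $N\ge1/\delta$. Thus $\|Y-\E[Y]\|_q\le\|Y-Y'\|_q\le C\delta s$.
\end{proof}

\subsection{Nonrandom scaling bias}\label{bias-section}
Define the bias $f(v):=\sup_x\E[\xi(x,x+v)]$. The function $\mu+f$ is subadditive, and $f(nv)/n\to0$ by (P3), so $f\ge0$. By $\Z^d$-invariance and the triangle inequality, $\E[\xi(x,x+v)]\ge f(v)-C_L$ for every $x$. Since the gauge is valid,
\begin{equation}\label{bias-trivial}
f(v)\le s\quad\text{whenever $(r,a,s)$ is admissible, $\hat v\preceq a$ and $\mu(v)\le2r$.}
\end{equation}
We first compare $\xi$ with the bias uniformly over all pairs. Here the volume weight is used a second time, to control the pairs whose endpoints cannot be moved cheaply.

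\begin{lem}\label{uniform}
Let $0<\eta\le1/100$ and let $\delta$ be small in terms of $d$ and $\eta$. Let $(r,a,s)$ be admissible, with $r$ large and $s\le2r^{0.51}$. For each $z$ there is a random variable $G\ge0$, with $\|G\|_q\le C\eta^\alpha s$, such that
\[
f((1+4\eta)v)-G\le\xi(x,x+v)\le f((1-4\eta)v)+G
\]
for all $(x,x+v)\in\Pi_z(a)$ with $\mu(v)\le2r$.
\end{lem}
\begin{proof}
Let $\rho:=\eta^{2/\delta}$ and partition $\Pi_z(a)$ into $\rho^2$-cells. Taking a maximum over the cells multiplies an $L^q$ bound by at most $(5/\rho^2)^{2D/q}\le2/\eta$.

\emph{Step 1. Short pairs and thin cells.} By subadditivity, \eqref{scaling} and~\eqref{bias-trivial}, we have $f((1+4\eta)v)\le f(v)+(4\eta)^\alpha s$. So, in this step, it suffices to bound $|\xi(x,x+v)|$ and $f(v)$. If $\mu(v)\le2\eta r$, they are at most $\cE_z(\eta r,a)$ and $\eta^\alpha s$ respectively, and $\|\cE_z(\eta r,a)\|_q\le\eta^\alpha s$.

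Call a cell thin if it contains a pair with $\hat v+2se\not\succeq\rho a$. Such a cell fits in $b:=\hat v+2se+3\rho^2a$, where $b\preceq6a$ and $b\not\succeq4\rho a$. By Lemma~\ref{volume}(ii), the triple $(r,b,2\eta^2s)$ is admissible. Hence, over the pairs with $\mu(v)\le2r$ in all thin cells, the supremum of $|\xi|$ has $L^q$ norm at most $4\eta s$, and $f(v)\le2\eta^2s$.

\emph{Step 2. The remaining pairs.} Put $\xi_t(x,v):=\xi(x-tv,x+v+tv)$. We claim that, if $(x,x+v)$ and $(x',x'+v')$ are remaining pairs in one cell and $|t|\le2\eta$, then
\begin{equation}\label{sandwich}
\xi_{t+\eta}(x,v)\le\xi_t(x',v')+G_0,\qquad G_0:=4\eta s+2\cE_{z-3a_x}(4\eta r,9a).
\end{equation}
Travel from $x-(t+\eta)v$ to $x+(1+t+\eta)v$ by way of $x'-tv'$ and $x'+(1+t)v'$. The first and last displacements are the spatial parts of
\begin{align*}
c_1&:=\eta(\hat v+2se)+(\hat{x'-z}-\hat{x-z})-t(\hat{v'}-\hat v),\\
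c_2&:=\eta(\hat v+2se)-(\hat{x'-z}-\hat{x-z})-(1+t)(\hat{v'}-\hat v).
\end{align*}
Since $\hat v+2se\succeq\rho a$ and $3\rho^2\le\eta\rho$, we have $0\preceq c_k\preceq2\eta(\hat v+2se)\preceq a$ for $k=1,2$. So $\mu$ is at most $8\eta r$ on both displacements, and both connecting pairs lie in $\Pi_{z-3a_x}(9a)$ by Lemma~\ref{pairs}(ii). Moreover,
\[
c_1+(1+2t)\hat{v'}+c_2=(1+2t+2\eta)\hat v+4\eta se,
\]
so the four points have defect at most $4\eta s$. The triangle inequality gives~\eqref{sandwich}. By~\eqref{scaling}, $\|G_0\|_q\le C\eta^\alpha s$.

Choose one remaining pair $(x_0,x_0+v_0)$ in each cell that has one. For $w=(1\pm2\eta)v_0$, we have $\eta r\le\mu(w)\le3r$ and $\hat w+4se\preceq6a$, so $(\mu(w),\hat w+4se,4s)$ is admissible. Let $G_1$ be the maximum of $|\xi_{\pm\eta}(x_0,v_0)-\E[\xi_{\pm\eta}(x_0,v_0)]|$ over the cells and signs. By Proposition~\ref{concentration}, $\|G_1\|_q\le C\delta s/\eta\le\eta s$. Applying~\eqref{sandwich} once pointwise and once in expectation gives
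\[
\xi_0(x,v)\le\xi_{-\eta}(x_0,v_0)+G_0\le\E[\xi_{-2\eta}(x,v)]+\E[G_0]+G_0+G_1,
\]
and likewise
\[
\xi_0(x,v)\ge\xi_{\eta}(x_0,v_0)-G_0\ge\E[\xi_{2\eta}(x,v)]-\E[G_0]-G_0-G_1.
\]
Finally, $\E[\xi_{\pm2\eta}(x,v)]$ is within $C_L\le\eta s$ of $f((1\pm4\eta)v)$.
\end{proof}

To improve~\eqref{bias-trivial}, we cut a longer geodesic into short pieces and select some of them, in the spirit of Alexander~\cite{Alexander}.

\begin{lem}\label{bias}
Let $M\ge4$ be an integer and let $\delta$ be small in terms of $d$ and $M$. Let $(r,a,s)$ be admissible, with $r$ large and $s\le r^{0.51}$. If $\hat v\preceq a$ and $\mu(v)\le2r$, then $f(v)\le CM^{-\alpha}s$.
\end{lem}
\begin{proof}
We may assume $v\ne0$. Put $\eta:=M^{-4}$, $\lambda:=1+4\eta$ and $A:=2\Lambda_0Ma$. For small $\delta$, both $(2Mr,Ma,2\sqrt Ms)$ and $(r,A,2s)$ are admissible. Apply Lemma~\ref{confinement} to the first triple and Lemma~\ref{uniform} to the second, with $z=0$. By Markov's inequality, there is an environment in which a geodesic from $0$ to $Mv$ has defect at most $2\Lambda_0\sqrt Ms$, its ordered pairs lie in $\Pi_0(A)$, and
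\[
|\xi(0,Mv)|\le4\sqrt Ms,\qquad\cE_0(r,A)\le4s,\qquad G\le C\eta^\alpha s.
\]
Let $p$ be a subgradient of $\mu$ at $v$. Cut the geodesic at its first visits to the hyperplanes $p\cdot x=i\mu(v)/M$, for $0<i<M^2$. Let $v_i$ be the displacements of the $M^2$ pieces and $\xi_i$ their errors. The bound on the defect gives $\mu(v_i)\le3r/M$, so $|\xi_i|\le4s$ and $f(\lambda v_i)\le\xi_i+G$. Since $\theta$ is additive along the geodesic,
\[
\sum_i(\mu+f)(\lambda v_i)\le\lambda\theta(0,Mv)-4\eta\sum_i\xi_i+M^2G\le\lambda M\mu(v)+C\sqrt Ms.
\]

Minimize $\sum_it_i(\mu+f)(\lambda v_i)$ over the polytope of $t\in[0,1]^{M^2}$ with $\sum_it_i\lambda v_i=v$. The choice $t_i=1/(\lambda M)$ shows that the minimum is at most $\mu(v)+CM^{-1/2}s$. It is attained at a vertex, where at most $d$ coordinates lie outside $\{0,1\}$. For those coordinates, \eqref{scaling} and~\eqref{bias-trivial}, with scale $2r/M$ and vector $2A$, give $f(t_i\lambda v_i)\le CM^{-\alpha}s$. By subadditivity and $f\ge0$,
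\[
(\mu+f)(v)\le\sum_i(\mu+f)(t_i\lambda v_i)\le\mu(v)+CM^{-1/2}s+CM^{-\alpha}s.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{bootstrap}]
If $s\le r^{0.51}$ and $r$ is large, then Lemmas~\ref{uniform} and~\ref{bias}, with $\eta=M^{-4}$, give $\|\cE_z(r,a)\|_q\le CM^{-0.49}s$. Here $C$ depends only on $d$. Fix $M=M(d)$ so that $CM^{-0.49}\le1/4$, and then fix $\delta=\delta(d)$ small enough for all of the preceding results.

For the other case, note that if $h(a)\ge1$, the points of pairs in $\Pi_z(a)$ lie within $C_La_t\le C_L\vol(a)$ of $z$, by Lemma~\ref{volume}(i). So (P3) gives, for every $r\ge1$ and without reference to a gauge,
\begin{equation}\label{apriori}
\|\cE_z(r,a)\|_q\le K_0r^{1/2}\vol(a)^{\delta/2},\qquad K_0=K_0(d,L)\ge1.
\end{equation}
For an admissible triple, $\vol(a)^\delta\le sr^{-\alpha}$, so the right side is at most $K_0(r^{1-\alpha}s)^{1/2}$. This is at most $s/4$ if $s>r^{0.51}$ and $r$ is large.
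\end{proof}

\subsection{A shape theorem}
We now iterate Proposition~\ref{bootstrap}.

\begin{thm}\label{shape}
Assume \textup{(P1)--(P3)}. There is $\gamma=\gamma(d)>0$ such that, for every $T\ge1$,
\[
\Big\|\sup_{x,y\in B_T}|\xi(x,y)|\Big\|_2\le C_LT^{1/2-\gamma}\quad\text{and}\quad\P\Big[\sup_{x,y\in B_T}|\xi(x,y)|>C_LT^{1/2-\gamma}\Big]\le C_L\exp(-T^{2\gamma}).
\]
\end{thm}
\begin{proof}
\emph{Step 1. The moment bound.} Let $K:=K_0r_0^{1/2}$ and consider the gauges
\[
\sigma_n(r):=K\max(r^\alpha,2^{-n}r^{1/2}).
\]
By~\eqref{apriori}, $\sigma_0$ is valid. Suppose that $\sigma_n$ is valid and that $(r,a,s)$ is admissible for $\sigma_{n+1}$. If $r\le r_0$, then~\eqref{apriori} gives $\|\cE_z(r,a)\|_q\le s$. If $r>r_0$, note that $(r,4a,4s)$ is admissible for $\sigma_n$, because $\sigma_n\le2\sigma_{n+1}$. Proposition~\ref{bootstrap} then gives $\|\cE_z(r,a)\|_q\le\|\cE_z(r,4a)\|_q\le s$. So every $\sigma_n$ is valid, and hence so is the gauge $Kr^\alpha$.

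Take $r=C_LT$ and $a=re$, with $C_L$ large enough that $B_T\times B_T\subseteq\Pi_0(a)$. The triple $(r,a,Kr^{\alpha+D\delta})$ is admissible once $T\ge C_L$. Using (P3) for smaller $T$, we get
\begin{equation}\label{moment}
\Big\|\sup_{x,y\in B_T}|\xi(x,y)|\Big\|_q\le C_LT^{1/2-D\delta}.
\end{equation}

\emph{Step 2. The tail bound.} Let $r=\mu(v)$ be large, let $p$ be a subgradient of $\mu$ at $v$, and put $M:=\lceil r^\delta\rceil$. Let $X$ be the minimum of $\sum_i\tau(x_{i-1},x_i)$ over sequences $0=x_0,\dots,x_M=v$ with $p\cdot x_i=ir/M$ whose steps have excess at most $r^{0.52}$. These steps are aligned and lie in $B_{C_Lr}$. By~\eqref{crude} and Lemma~\ref{slab}, $|X-\theta(0,v)|\le Mr^{1/3}$ on $\Omega_r$.

As in Lemma~\ref{chains}(ii), the martingale differences of $X$ satisfy $|d_i|\le w_i+\E[w_i]$, where $w_i$ is the supremum of $|\tau(x,y)-\mu(y-x)|$ over the $i$th steps. The $w_i$ are independent. By~\eqref{moment}, $\|w_i\|_2\le C_Lr^{1/2-D\delta}$. By (P3), $w_i\le r^{\delta/8}(r/M)^{1/2}+r^{1/3}$ outside an event of probability $\exp(-r^c)$. Apply~\eqref{freedman} with
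\[
w=r^{1-\delta},\qquad u=r^{1/2-\delta/3},\qquad t=r^{1/2-\delta/4}.
\]
It follows that $\theta(0,v)$ is within $2t$ of $\E[X]$, except with probability $\exp(-r^c)$. By~\eqref{moment}, it is within $t$ of $\mu(v)$ with probability at least $\frac12$. Hence $|\E[X]-\mu(v)|\le3t$, and
\[
\P[|\xi(0,v)|>5r^{1/2-\delta/4}]\le\exp(-r^c).
\]
Take a union bound over lattice pairs in $B_{T+\sqrt d}$ at distance at least $T^{1/2}$. Closer pairs and rounding errors are handled by (P3) with $\lambda=T^{1/8}$. The theorem follows for any sufficiently small $\gamma\le\delta/4$.
\end{proof}

\section{Proofs of the main results}\label{results}
\subsection{Homogenization of solutions}
Let $\mathcal S_t:=\{v\mid\mu(v)\le t\}$. The effective Hamiltonian is $\overline H(p)=\max_{v\in\mathcal S_1}p\cdot v$, and the solutions of~\eqref{g-eqn} and~\eqref{eff-eqn} have the control representations (see~\cite[Section 4]{C1})
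\begin{equation}\label{representation}
u^\varepsilon(t,x)=\sup_{\varepsilon\mathcal R_{t/\varepsilon}(x/\varepsilon)}u_0,\qquad\overline u(t,x)=\sup_{x+\mathcal S_t}u_0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
Summing the tail bound of Theorem~\ref{shape} over integer radii gives $T_0\ge1$, with $\E[\exp(T_0^\gamma)]\le C_L$, such that $|\xi|\le C_LT^{1/2-\gamma}$ on $B_T\times B_T$ for all $T\ge T_0$. Fix $T\ge T_0$, $t\le T$ and $x\in B_T$. All points below lie in $B_{C_LT}$, where $|\xi|\le w:=C_LT^{1/2-\gamma}$. We claim that the Hausdorff distance between $\mathcal R_t(x)$ and $x+\mathcal S_t$ is at most $C_Lw$.

If $y\in\mathcal R_t(x)$, then $\mu(y-x)\le t+w$, so $y$ is within $C_Lw$ of $x+\mathcal S_t$. Conversely, let $y\in x+\mathcal S_t$. There is a point $y'$ on the segment from $x$ to $y$ with $|y-y'|\le C_Lw$ and $\mu(y'-x)\le\max(t-w,0)$. Then $\theta(x,y')\le t$. After reaching $y'$, repeat a controlled loop from $y'$ to a point at unit distance and back. The loop can be chosen with positive duration at most $C_Lw$. By the speed limit, the position at time $t$ is within $C_Lw$ of $y$. This proves the claim.

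For $T\ge\varepsilon T_0$, apply the claim with $T/\varepsilon$ in place of $T$. By~\eqref{representation}, on $[0,T]\times B_T$ we have
\[
|u^\varepsilon-\overline u|\le C_L\Lip(u_0)\,\varepsilon\,(T/\varepsilon)^{1/2-\gamma}.\qedhere
\]
\end{proof}

\subsection{First-passage percolation}
\begin{proof}[Proof of Theorem~\ref{fpp}]
Here $C_L,c_L$ depend on $d$ and the law of the weights. We verify (P1)--(P3) for $\theta(x,y):=T([x],[y])$. Under our assumptions, $\mu$ extends to a norm and optimal lattice paths exist~\cite{ADH}. As geodesics, take the subarcs of curves which run straight from $x$ to $[x]$, follow an optimal lattice path to $[y]$, and run straight to $y$. This gives (P1). Define $\theta^U$ and $\cG(U)$ using only the edges with both ends in $\{[w]\mid w\in U\}$. This gives (P2), with range $\sqrt d$.

For $x\in\Z^d$ with $|x|\ge2$, the concentration inequalities of Kesten~\cite{Kesten} and Talagrand~\cite{Talagrand} and the theorem of Alexander~\cite{Alexander} (see~\cite[Chapter 3]{ADH}) give
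\[
\P\big[|T(0,x)-\E[T(0,x)]|>\lambda|x|^{1/2}\big]\le C_Le^{-c_L\lambda}\qquad(0\le\lambda\le c_L|x|^{1/2})
\]
and $0\le\E[T(0,x)]-\mu(x)\le C_L|x|^{1/2}\log|x|$. After a change of constants, the first bound extends to all $\lambda$. Indeed, monotonicity covers $\lambda\le C_L|x|^{1/2}$, and beyond that we apply a Chernoff bound to the weight of a fixed path with at most $d|x|$ edges. The same Chernoff bound handles $|x|<2$. A union bound gives (P3), and the moment bound of Theorem~\ref{shape} finishes the proof.
\end{proof}

\end{document}
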